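\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\g}{\mathfrak g}
\newcommand{\Q}{\mathsf Q}
\newcommand{\Ric}{\mathcal R_0}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\tm}{t_{\mathrm{mix}}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\hs}[1]{\lVert#1\rVert_{\mathrm{HS}}}
\title{Hitting times and the mixing of Kac's walk on $\SO(n)$\\ in a prescribed geometry}
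\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider Kac's walk on $\SO(n)$ when only the coordinate planes given by the edges of a graph may be rotated. On every regular graph, the total-variation mixing time is at most a constant times the hitting time of the graph, provided that the hitting time exceeds the relaxation time by a fixed power of $\log n$. The constant is explicit. In particular, the walk mixes in $\Theta(n^2)$ steps on all regular expanders and on tori of dimension at least three, although only $O(n)$ planes may be available. On the hypercube and on expanders of growing degree, including the complete graph, there is cutoff at the dimension $\binom n2$. The planes need not be chosen at random: a product of $(1+o(1))n/\log_2n$ random butterfly matrices is close to Haar measure, and this number is optimal. On an arbitrary connected graph we obtain the mean hitting time multiplied by $O(\log n)$. The proof uses a Newton iteration in which the same angles correct a displacement many times, while their joint law is preserved exactly.
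\end{abstract}

{\small\tableofcontents}

\section{Introduction and results}\label{sec:intro}
Let $G=([n],E)$ be a connected simple graph, and let $N=\binom n2=\dim\SO(n)$. For a pair $e=\{x,y\}$ with $x<y$, put $a_e=\mathbf e_x\mathbf e_y^T-\mathbf e_y\mathbf e_x^T$. A step of \emph{Kac's walk on $G$} draws an edge $e$ and an angle $\theta$, uniformly and independently, and multiplies the current matrix on the left by $\exp(\theta a_e)$. The complete graph gives the classical walk. We write $\tm$ for the first time at which the total-variation distance from Haar measure $\pi$ is at most $\epsilon$. This time does not depend on the starting matrix. Throughout, $\epsilon\in(0,1)$ is fixed, $n$ is large, and $o(1)$ is uniform over graphs. Fewer than $N$ angles give a singular law, so $\tm\ge N$.

Our bounds involve only a random walk on $G$. Let $p_e=1/|E|$ on edges and $p_e=0$ on other pairs, and put
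\[
 L=\sum_{e=\{x,y\}}p_e(\mathbf e_x-\mathbf e_y)(\mathbf e_x-\mathbf e_y)^T .
\]
A particle that crosses the selected edge whenever it sits at one of its ends has transition matrix $I-L$. Let $\lambda$ be its spectral gap. Let $K$ be the average, and $H$ the maximum, of its expected hitting times between distinct vertices. Write $\psi$ for the pseudoinverse of $L$, and $r_{xy}=\psi_{xx}+\psi_{yy}-2\psi_{xy}$ for the effective resistance. The expected hitting time of $y$ from $x$ is $n(\psi_{yy}-\psi_{xy})$, and one has the standard relations
\begin{equation}\label{eq:network}
 K=\frac n{n-1}\Tr\psi\ge N,\quad \lambda^{-1}\le K\le H\le n^4,\quad
 \max|\psi|\le\max r\le\frac{2H}n,\quad \sum_ep_er_e=n-1 .
\end{equation}
If $G$ is $\Delta$-regular, the test function $\mathbf e_x-\mathbf e_y$ gives $r_e\ge n\Delta/(\Delta+1)$ on edges. Hence
\[
 \kappa:=\max_{e\in E}\bigl((n-1)/r_e\bigr)^2\in[1,(1+1/\Delta)^2],
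\]
and $\kappa=1$ if $G$ is edge-transitive. On the complete graph $K=H=N$.

\begin{theorem}\label{thm:main}
For every connected regular graph,
\[
 \tm\le(1+o(1))\max\Bigl\{\kappa(2K-N),\ \frac{H}{\log^2n},\ \frac{\log^{30}n}{\lambda}\Bigr\}.
\]
In particular, $\tm=O(H+\lambda^{-1}\log^{30}n)$.
\end{theorem}

At the price of one logarithm, regularity and the relaxation term can be dropped.

\begin{theorem}\label{thm:all}
For every connected graph, $\tm\le CK\log n$, where $C$ is an absolute constant.
\end{theorem}

The method also applies to deterministic schedules. Suppose that $E$ is partitioned into $\Delta$ perfect matchings. The \emph{sweep} rotates the edges in a fixed cyclic order, one matching after another, with independent uniform angles. Time is still counted in single rotations. Place two tokens on the ends of an edge that has just been rotated, and let each later rotation exchange the contents of its two vertices with probability $1/2$. Count how many of the next $N/\log n$ rotations act on the pair then occupied by the tokens. Let $g$ be the largest expectation of this count over the starting edges.

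\begin{theorem}\label{thm:sweep}
If $\Delta^2\lambda^{-1}\log^{30}n\le N$ and $g\le\log n$, the sweep satisfies $\tm\le(1+o(1))(1+2g)N$.
\end{theorem}

One sweep of the hypercube, direction by direction, is a \emph{butterfly matrix} with $\frac12n\log_2n$ independent angles.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] If $G$ is $\Delta$-regular and its simple random walk has spectral gap at least $\gamma>0$, then
\[
 1+\frac1{2\Delta}-o(1)\le\frac{\tm}N\le1+\frac{C_\gamma}\Delta+o(1).
\]
Thus $\tm=\Theta(n^2)$ on regular expanders, and there is cutoff at $N$ if and only if $\Delta\to\infty$.
\item[(b)] Kac's walk on the hypercube has cutoff at $N$. Products of independent butterfly matrices have cutoff at $n/\log_2n$ factors.
\item[(c)] On the discrete torus of fixed dimension $d\ge3$ with $n$ vertices, $N\le\tm\le(2\mathsf G_d-1+o(1))N$. Here $\mathsf G_d$ is the expected number of visits of simple random walk on $\mathbb Z^d$ to its starting point. For $d=1$, $\tm=\Theta(n^3\log n)$. For $d=2$, $cn^2\log n\le\tm\le Cn^2\log^2n$.
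\item[(d)] There are $(k-1)$-regular graphs with $\tm\asymp K\asymp H\asymp kn^2$, uniformly for $5\le k\le n/\log^{30}n$ with $k\mid n$.
\end{enumerate}
\end{corollary}

For example, on the three-dimensional torus the mixing time lies between $N$ and $2.04N$. On the complete graph, part~(a) replaces the bound $26600N$ of Jiang~\cite{Jiang26} by $(1+o(1))N$, and answers the cutoff question left open there. All our upper bounds remain valid, with high probability, after conditioning on the sequence of edges.

\subsection{Why reusing angles is useful}
To couple two nearby copies of the walk, one shifts the angles so as to cancel their displacement $h\in\mathfrak{so}(n)$. Such a shift preserves the law of the angles if its $s$th component does not depend on the $s$th angle. The displacement left over is $Rh$, for a random operator $R$. Using successive blocks of angles once each makes $R$ decay exponentially. Since polynomial accuracy is needed, this costs a factor $\log n$.

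We instead go back to the old angles. Suppose that they leave the residual $R$, of normalized mean square $\delta$. A short new block can produce the displacement $(I+X)z$ for a requested $z$, where the error $X$ is centered and has mean square $1/q$. Here $q$ is small and proportional to the length of the block. Request $z=\alpha Rh$, and pass the error $Xz$ back to the old angles. The new residual is
\begin{equation}\label{eq:idea}
 (1-\alpha)R-\alpha RXR,\qquad\text{with mean square}\quad\frac{\delta^2}{q+\delta}\quad\text{when }\alpha=\frac q{q+\delta}.
\end{equation}
So $\delta$ falls by about $q$ per block until it is of order $q$, and then converges quadratically. The first regime gives the leading constant, and the second removes the logarithm.

Two facts make this legitimate. First, $X$ spreads every vector over all directions, so the request sent back depends very little on any one old angle. This holds however strongly neighboring rotations interact, and it is what allows bounded degree. Second, a matrix entry of the walk is a sum over paths, each of which meets only a fraction $O(1/n)$ of the rotations. This bounds the total influence of the angles on a residual by the size of that residual, however small it has become.

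\subsection{A reading map and the main estimates}
Sections~\ref{sec:cov} and~\ref{sec:haar} contain the preliminary estimates. Sections~\ref{sec:newton}--\ref{sec:exact} construct the correction. Section~\ref{sec:tv} passes to total variation and proves the theorems, and Section~\ref{sec:cutoff} proves the corollary. With $\ell=\log n$, and $\cT$ the target time, the construction meets the following bounds.
\begin{center}\small
\begin{tabular}{ll}
\toprule
Quantity & Bound\\
\midrule
Rotations used by the Newton iteration & $(1+o(1))\cT$\\
Mean square of its residual & smaller than any power of $1/\ell$\\
Dependence of a control on its own angle & $n^{-1/3}$\\
Rotations used to make the correction exact & $o(\cT)$\\
Expected squared norm of the final residual & $n^{-90}$\\
\bottomrule
\end{tabular}
\end{center}

\section{Historical background and related work}\label{sec:history}
\subsection{The complete graph}
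The walk goes back to Kac's collision model~\cite{Kac} and to Hastings's proposal for sampling orthogonal matrices~\cite{Hastings}. Its spectral gap was determined by Maslen~\cite{Maslen} and by Carlen, Carvalho and Loss~\cite{CCL}. The principal mixing bounds for the whole matrix are as follows.
\begin{center}\small
\begin{tabular}{lll}
\toprule
Work & Distance & Upper bound\\
\midrule
Oliveira~\cite{Oliveira} & Wasserstein & $O(n^2\log n)$\\
Jiang~\cite{Jiang17} & total variation & polynomial\\
Pillai--Smith~\cite{PS18} & total variation & $O(n^4\log n)$\\
Pillai--Smith~\cite{PS26}, preprint & total variation & $O(n^2\log n)$\\
Jiang~\cite{Jiang26}, preprint & total variation & $O(n^2)$\\
\bottomrule
\end{tabular}
\end{center}
A quadratic bound was also announced in the withdrawn preprint~\cite{Liu}, none of whose results is used here. Cutoff is known for the conjugation-invariant variant~\cite{HJ}, and for one column started at a coordinate vector~\cite{JM}.

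\subsection{Graphs and fixed schedules}
In hardware and in fast transforms, the available planes are usually restricted. Shou, Iosue, Wang, Galitski and Gorshkov~\cite{Shou} study random optical networks in general geometries through one- and two-particle walks, and obtain depth bounds for entanglement and for Wasserstein distance. Theorem~\ref{thm:all} is a total-variation relative of those bounds. It also parallels the hitting-time bounds for the interchange process in~\cite{AF,Jonasson}. Sepehri~\cite{Sepehri} treats sweeps separated by uniform permutations, in Wasserstein distance. Random butterfly matrices are studied in~\cite{Trogdon}, and Shou and Gorshkov~\cite{SG} prove mixing of a single column of a butterfly network. We know of no earlier total-variation bound of order $n^2$ for the whole matrix on a sparse graph.

\subsection{What is borrowed}
From~\cite{Jiang26} we take the averaging of each control over its own angle, the comparison of short stretches of the walk with Haar rotations, and the localized integration by parts in Lemma~\ref{lem:tv}. The Jacobian viewpoint is that of~\cite{Jiang17,PS18,PS26}. The correction used for Theorem~\ref{thm:all} is Oliveira's~\cite{Oliveira}. The decomposition of covariances into Ricci and Weyl parts appears in~\cite{Liu}. Combining a Wasserstein bound with a regularity bound for the same law is a familiar device in Malliavin calculus~\cite{BC}. Exact gap identities for the energies of one column on arbitrary graphs are proved in~\cite{CQS}; we need a cruder bound on the whole group, and prove it below. The recursion~\eqref{eq:idea} resembles the Newton--Schulz iteration for a matrix inverse. Its use for coupling, and the path bound on influences, appear to be new.

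\section{Covariances, tokens, and elementary estimates}\label{sec:cov}
Give $\g=\mathfrak{so}(n)$ the inner product $\frac12\Tr(h^Tk)$. The $a_e$ are then an orthonormal basis, and $\SO(n)$ has diameter at most $\pi\sqrt n$. Let $\rho$ be the adjoint representation. We write $|\cdot|$ for the norm of a vector, $\|\cdot\|$ for the operator norm, and $\|A\|_2^2=\hs A^2/N$. The letters $c,C$ denote positive absolute constants.

A \emph{word} is a sequence $e_1,\dots,e_T$ of edges. Its \emph{gates} are the matrices $\exp(\theta_sa_{e_s})$, with independent uniform angles. Let $F_s$ be the product of the first $s$ gates, and $F=F_T$. Put
\[
 w_s=F^{-1}\partial_{\theta_s}F=\rho(F_{s-1})^*a_{e_s},\qquad J=(w_1,\dots,w_T),\qquad B=JJ^*=\sum_sw_sw_s^*.
\]
We call $B$ the \emph{covariance} of the word. The unit vector $w_s$ depends only on the angles before $s$. Increasing $\theta_s$ by $\phi$ multiplies each $F_t$, $t\ge s$, on the right by $\exp(\phi w_s)$. Thus, with $W=\rho(\exp\phi w_s)$,
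\begin{equation}\label{eq:W}
 w_t\mapsto W^*w_t\quad(t>s),\qquad Ww_s=w_s,\qquad \rank(W-I)\le2n .
\end{equation}

A \emph{correction} is a smooth $T\times N$ matrix function $U$ of the angles whose $s$th row does not depend on $\theta_s$. It may depend on the word. Its \emph{residual} is $Z=I-JU$. Lemma~\ref{lem:tv} shows that mixing follows once we have a correction with
\begin{equation}\label{eq:goal}
 \E\hs U^2\le n^{10},\qquad \E\hs Z^2\le n^{-90}.
\end{equation}

\subsection{Two tokens}
For a function $f$ on pairs, let $\diag f$ be the operator $a_z\mapsto f(z)a_z$. Put $\Q_ef=\frac12(f+f\circ\tau_e)$, where $\tau_e$ is the transposition of $e$. If $e=\{x,y\}$, then $O=\rho(\exp\theta a_e)$ rotates each plane spanned by $a_{xv},a_{yv}$ through the angle $\pm\theta$, and fixes the other basis vectors. Therefore
\begin{equation}\label{eq:token}
 \E_\theta\,O^*(\diag f)O=\E_\theta\,O(\diag f)O^*=\diag(\Q_ef).
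\end{equation}
The kernel $\Q_e$ moves two tokens as in the introduction. They \emph{meet} at step $t$ if they then occupy $e_t$. By~\eqref{eq:token}, for $s<t$,
\begin{equation}\label{eq:overlap}
 \E\ip{w_s}{w_t}^2=\PP\{\text{tokens placed on $e_s$ after step $s$ meet at step $t$}\}.
\end{equation}

\begin{lemma}\label{lem:norm}
Let the word be deterministic or have independent letters. Suppose that, from every pair and every time, the expected number of later meetings is at most $A$, where $A\ge1$. Then $\PP\{\|B\|>t\}\le2Ne^{-t/(3A)}$.
\end{lemma}
\begin{proof}
First fix the word and $\vartheta>0$. Define $f_T=1$ and $f_{s-1}=e^{\vartheta\mathbf 1_{e_s}}\Q_{e_s}f_s$. Thus $f_0(z)=\E e^{\vartheta\mathcal N_z}$, where $\mathcal N_z$ counts the meetings of tokens started at $z$. Put
\[
 \Phi_s=\Tr\exp\Bigl(\vartheta\sum_{t\le s}w_tw_t^*+\rho(F_s)^*\diag(\log f_s)\rho(F_s)\Bigr).
\]
Lieb's concavity theorem gives $\E\Tr e^{S+Y}\le\Tr e^{S+\log\E e^Y}$ for fixed symmetric $S$ and random symmetric $Y$~\cite[Corollary~3.3]{Tropp}. With $e=e_s$, the projection $a_ea_e^*$ commutes with $O^*\diag(\log f_s)O$. Hence~\eqref{eq:token} gives
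\[
 \E_\theta\exp\bigl(\vartheta a_ea_e^*+O^*\diag(\log f_s)O\bigr)=\diag f_{s-1}.
\]
So $\Phi_s$ is a supermartingale, and $\E\Tr e^{\vartheta B}\le\sum_z\E e^{\vartheta\mathcal N_z}$. Now average over the word. The Markov property gives $\E\binom{\mathcal N_z}k\le A^k$, so $\E(1+\frac1{2A})^{\mathcal N_z}\le2$. Take $\vartheta=1/(3A)$ and use Markov's inequality.
\end{proof}

\subsection{An explicit potential}
For uniformly chosen edges, the tokens have kernel $\Q=\sum_ep_e\Q_e$, which is symmetric and positive semidefinite. Use counting measure on pairs, and put $\cE(f)=\ip f{(I-\Q)f}$. Regard $\psi$ as a function on pairs, and let $v(e)=p_er_e$.

\begin{lemma}\label{lem:potential}
On every connected graph,
\begin{equation}\label{eq:potential}
 v-\frac2n=2(I-\Q)\psi,\qquad \sum_ep_er_e^2+8\cE(\psi)\le\frac{2(n-1)}n(2K-N).
\end{equation}
\end{lemma}
\begin{proof}
For $x\ne y$, the relation $L\psi=I-\mathbf{11}^T/n$ gives
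\[
 \sum_{z\ne x,y}p_{xz}(\psi_{zy}-\psi_{xy})=\frac1n-p_{xy}(\psi_{yy}-\psi_{xy}).
\]
Adding the same identity with $x,y$ exchanged proves the first formula.

Since $\sum_{x<y}\psi_{xy}=-\frac12\Tr\psi$, that formula yields $8\cE(\psi)=4\ip v\psi+\frac4n\Tr\psi$. Let $D(x)=\psi_{xx}$, so that $2\psi_{xy}=D(x)+D(y)-r_{xy}$. The diagonal entries of $L\psi$ give $\sum_yp_{xy}r_{xy}=2(1-\frac1n)-LD(x)$. Consequently
\[
 \sum_{x<y}p_{xy}r_{xy}\bigl(D(x)+D(y)\bigr)=2\Bigl(1-\frac1n\Bigr)\Tr\psi-\ip D{LD}\le2\Bigl(1-\frac1n\Bigr)\Tr\psi .
\]
The left side of the inequality in~\eqref{eq:potential} is therefore at most $4\Tr\psi-\sum p_er_e^2$. Finally, $\sum p_er_e^2\ge(n-1)^2$ by~\eqref{eq:network}.
\end{proof}

\section{Comparison with Haar rotations}\label{sec:haar}
Let $\Pi_e$ be the projection on $L^2(\pi)$ that averages over left multiplication by $\exp(\theta a_e)$. We use two published spectral gaps. For $f$ of mean zero, \cite{CCL,Maslen} give
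\begin{equation}\label{eq:CCL}
 \frac1N\sum_{\text{all pairs }e}\|f-\Pi_ef\|^2\ge\frac1{2n}\|f\|^2 .
\end{equation}
By the theorem of Caputo, Liggett and Richthammer~\cite{CLR}, in every unitary representation of $S_n$ without invariant vectors,
\begin{equation}\label{eq:CLR}
 \sum_ep_e(I-\tau_e)\succeq\lambda I .
\end{equation}

\begin{lemma}\label{lem:gap}
If $G$ is regular and $f$ has mean zero, then $\mathcal D(f):=\sum_ep_e\|f-\Pi_ef\|^2\ge c\lambda\|f\|^2$.
\end{lemma}
\begin{proof}
Let $\mathfrak W$ be the group of signed permutation matrices of determinant one. Write $f=f_0+f_1$, where $f_0$ is the average of $f$ over the left action of $\mathfrak W$.

Replacing each circle by its subgroup of quarter turns decreases $\mathcal D$. The resulting form vanishes on $f_0$. It splits over the vectors fixed by the diagonal subgroup of $\mathfrak W$ and their orthogonal complement. On the fixed vectors, a quarter turn acts as a transposition, and~\eqref{eq:CLR} gives the gap $\lambda/2$. On the complement, keep only the half turns. They are diagonalized by the characters of the diagonal subgroup, indexed by nonempty proper subsets $A\subset[n]$. The corresponding eigenvalue is $\sum_{|e\cap A|=1}p_e\ge\lambda|A|(n-|A|)/n\ge\lambda/2$. Hence $\|f_1\|^2\le2\mathcal D(f)/\lambda$.

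Put $h_e=f_0-\Pi_ef_0$ for every pair $e$. The group $\mathfrak W$ permutes these vectors. They have a common norm $\xi$, and $\|f_0\|^2\le2n\xi^2$ by~\eqref{eq:CCL}. Let $k_e$ be $h_e$ minus its average over all pairs. The inner product $\ip{k_e}{k_{e'}}$ depends only on $|e\cap e'|$, is at most $\xi^2$ in absolute value, and has row sums zero. It is thus at most $C\xi^2/n$ for disjoint pairs. Two independent uniform edges of a regular graph intersect with probability at most $4/n$. So $\|\sum p_ek_e\|^2\le C\xi^2/n$. As $f_1$ is orthogonal to invariant vectors,
\[
 \xi^2=\sum_ep_e\ip{h_e}{f_0}=\sum_ep_e\ip{h_e}{f-\Pi_ef}-\Bigl\langle\sum_ep_ek_e,f_1\Bigr\rangle
 \le\xi\bigl(\mathcal D(f)^{1/2}+Cn^{-1/2}\|f_1\|\bigr).
\]
Therefore $\|f_0\|^2\le4n\mathcal D(f)+C\|f_1\|^2$. Since $\lambda\le2/(n-1)$, this is at most $C\mathcal D(f)/\lambda$.
\end{proof}

\begin{lemma}\label{lem:transfer}
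Let $V\in\SO(n)$ be random, and suppose that $f\mapsto\E f(V\,\cdot)$ has norm at most $\eta$ on functions of mean zero. Every polynomial $\Phi$ of degree at most $d$ in the matrix entries satisfies
$|\E\Phi(V)-\int\Phi\,d\pi|\le\eta\,(n^2+1)^{d/2}\sup_{\SO(n)}|\Phi|$.
\end{lemma}
\begin{proof}
These polynomials form a translation-invariant space of dimension at most $(n^2+1)^d$. Its reproducing kernel is constant on the diagonal, so $\|\cdot\|_\infty\le(n^2+1)^{d/2}\|\cdot\|_{L^2}$ on this space. Apply this to $\E\Phi(V\,\cdot)-\int\Phi\,d\pi$.
\end{proof}

Put $\ell=\log n$. Call an event \emph{overwhelming} if its complement has probability at most $n^Ce^{-\ell^5}$. We only ever intersect polynomially many such events. We use the concentration inequality of~\cite[Theorem~5.17]{Meckes}: a function of independent Haar rotations that is $1$-Lipschitz for the $\ell^2$ sum of the Hilbert--Schmidt metrics exceeds its mean by $t$ with probability at most $e^{-cnt^2}$.

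Let $w=\rho(\Omega)a_e$ with $\Omega$ Haar. The matrix $-w^2$ is the projection onto the plane of $w$. For a covariance $B=\sum w_sw_s^*$, define the traceless $n\times n$ matrix
\[
 \Ric B=\sum_s\Bigl(-w_s^2-\frac2nI\Bigr).
\]

\begin{lemma}\label{lem:isotropy}
Fix covariances $B_1,\dots,B_M$, and let $\Omega_1,\dots,\Omega_M$ be independent Haar rotations. Put
\[
 S=\sum_i\Bigl(\rho(\Omega_i)^*B_i\rho(\Omega_i)-\frac{\Tr B_i}NI\Bigr),\qquad
 \omega=\max\Bigl\{\frac{\sum_i\hs{B_i}^2}{1-3/n},\ \frac{\sum_i\hs{\Ric B_i}^2}{2-4/n}\Bigr\}.
\]
Then $\E S=0$. For fixed matrices $A,A'$ of compatible sizes,
\begin{align}
 \E\hs{ASA'}^2&\le9\omega\|A\|_2^2\|A'\|_2^2,\label{eq:iso1}\\
 \E\hs{ASA'}^2&\le\omega\bigl(\|A\|_2^2\|A'\|_2^2+C\|A\|^2\|A'\|^2/n\bigr).\label{eq:iso2}
\end{align}
Moreover, let $\|\cdot\|_*$ be a norm bounded by the operator norm, and fix $A_0$. With overwhelming probability, $\|A_0+ASA'\|_*$ exceeds its mean by at most $\ell^3\sqrt{M/n}\,\|A\|\,\|A'\|\max_i\|B_i\|$.
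\end{lemma}
\begin{proof}
The operators $ww^*$ span the space of algebraic curvature tensors. For $n\ge5$, this space is the orthogonal sum of the scalars and two inequivalent nontrivial irreducible representations of $\SO(n)$, the traceless Ricci part and the Weyl part~\cite[Chapter~1.G]{Besse}. The Ricci part consists of the maps $h\mapsto Dh+hD$, with $D$ symmetric and traceless. Such a map has squared norm $(n-2)\hs D^2$, and its inner product with $B$ is $\Tr(D\,\Ric B)$. So the Ricci component of $B$ has squared norm $\hs{\Ric B}^2/(n-2)$. For $ww^*$ this equals $(2-4/n)/(n-2)=2/n$, and the Weyl component has squared norm $1-2/n-1/N\ge1-3/n$.

By Schur's lemma, the two nonscalar components of a Haar conjugate are centered and uncorrelated. Each has a scalar covariance, proportional to its squared norm. These covariances add over independent summands. The covariance of $S$ is therefore at most $\omega$ times that of $ww^*$, and
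\[
 \E\hs{ASA'}^2\le\omega\,\E|Aw|^2|A'^*w|^2 .
\]
We have $\E|Aw|^2=\|A\|_2^2$, and concentration bounds the variance of $|Aw|^2$ by $C\|A\|^4/n$. This proves~\eqref{eq:iso2}.

The wedge product of two independent standard Gaussian vectors is $w$ times an independent radius. The fourth moment of a Gaussian bilinear form is at most nine times the square of its second moment. Hence $\E\ip wz^4\le9|z|^4/N^2$, and Cauchy--Schwarz gives~\eqref{eq:iso1}.

Finally, $S$ is Lipschitz in operator norm with constant $4\sqrt M\max_i\|B_i\|$. Concentration gives the last assertion.
\end{proof}

\section{Following a scalar recursion}\label{sec:newton}
The \emph{depth} of a word is the length of its longest subsequence in which consecutive edges intersect. We cut the walk into alternating \emph{idle} and \emph{active} segments. Only active angles will be shifted. The next three sections prove the following statement.

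\begin{proposition}\label{prop:main}
Let $N\le\cT\le n^5$ and $\Gamma=\cT/N$. Consider a random active word of length $b\in[\frac12,1]\,\cT\ell^{-25}$, with covariance $B$, and a random idle word of length at most $Cb/\ell$, with product $V$. Assume:
\begin{enumerate}
\item[(H1)] the operator $f\mapsto\E f(V\,\cdot)$ has norm at most $e^{-\ell^4}$ on functions of mean zero;
\item[(H2)] $\E\hs B^2\le(1+1/\ell)\Gamma b$ and $\E\hs{\Ric B}^2\le2b$;
\item[(H3)] with overwhelming probability, $\|B\|\le\Gamma\ell^8$, $\hs{\Ric B}^2\le b\ell^8$, and the active word has depth at most $20b/n$.
\end{enumerate}
Then some alternating concatenation of independent copies, of total length $(1+o(1))\cT$, has a correction satisfying~\eqref{eq:goal}.
\end{proposition}

Until the end of Section~\ref{sec:exact}, \emph{replace the product of every idle segment by an independent Haar rotation}. The $i$th active segment then contributes $\rho(\Omega_i)^*B_i\rho(\Omega_i)$ to the covariance. Here $B_i$ is its own covariance, and its \emph{frame} $\Omega_i$ is the product of everything before it. Given all active words and angles, the frames are independent and Haar.

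\subsection{Parameters and levels}
Put
\[
 q=\frac2{\log\ell},\qquad m=\lceil q^{-1}+6q^{-1/2}\rceil,\qquad
 M=\Bigl\lceil\Bigl(1+\frac{10}\ell\Bigr)\frac{q\cT}b\Bigr\rceil,\qquad
 \beta=\frac N{Mb},\qquad \Lambda=e^{\ell^{3/4}} .
\]
Then $2^m\le\ell^{2/5}$, $\ell^{24}\le M\le\ell^{25}$, and $\Lambda^m=n^{o(1)}$. The first $mM$ active segments form the \emph{base}. We divide them into $m$ consecutive \emph{levels} of $M$ segments each. A further $\lceil\ell\rceil$ active segments follow the base. Including the idle segments, the total length is $(1+O(\sqrt q))\cT$.

Define $\delta_0=1$ and
\[
 \alpha_k=\frac q{q+\delta_{k-1}},\qquad
 \delta_k=(1-\alpha_k)^2\delta_{k-1}+\frac{\alpha_k^2\delta_{k-1}^2}q=\frac{\delta_{k-1}^2}{q+\delta_{k-1}} .
\]
The sequence decreases by at least $q/(1+\sqrt q)$ while it exceeds $\sqrt q$, and by at least $q/3$ while it exceeds $q/2$. It is therefore at most $q/2$ after $q^{-1}+4q^{-1/2}+2$ steps. At least $q^{-1/2}$ steps remain, and at each of them $\delta_k/q\le(\delta_{k-1}/q)^2$. Also $\delta_k\ge\delta_{k-1}^2/2$. Thus
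\begin{equation}\label{eq:delta}
 \Lambda^{-1}\le\delta_m\le2^{-2^{1/\sqrt q}},
\end{equation}
and the right side is smaller than every fixed power of $1/\ell$.

For level $k$, set
\[
 X_k=\beta\sum_{s\in\text{level }k}w_sw_s^*-I .
\]
This is $\beta$ times the operator $S$ of Lemma~\ref{lem:isotropy}. By (H3), the variables $\hs{B_i}^2\le b\|B_i\|$ and $\hs{\Ric B_i}^2$ may be truncated at $\Gamma b\ell^8$. Hoeffding's inequality and (H2) then give $\omega\le(1+3/\ell)M\Gamma b$, except with probability $2e^{-2M\ell^{-18}}$. Hence, on an overwhelming event determined by the active words and angles, every level satisfies
\begin{equation}\label{eq:good}
 \beta^2\omega\le\Bigl(1-\frac1\ell\Bigr)\frac Nq,\qquad \beta\max_i\|B_i\|\le\ell^C,\qquad\|X_k\|\le\ell^C .
\end{equation}
In this section and the next we condition on such active words and angles.

Suppose that a matrix $A$ of rank at most $\ell n$ and a vector $y$ are independent of the frames of level $k$. By~\eqref{eq:iso1}, the mean square of $|AX_ky|$ is at most $\ell^Cn^{-1}\|A\|^2|y|^2$. Concentration then gives, with overwhelming probability,
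\begin{equation}\label{eq:spread}
 |AX_ky|\le\ell^Cn^{-1/2}\|A\|\,|y| .
\end{equation}

\subsection{The iteration}
Define $R_0=I$ and, for $1\le k\le m$,
\begin{equation}\label{eq:newton}
\begin{gathered}
 R_k=(1-\alpha_k)R_{k-1}-\alpha_kR_{k-1}X_kR_{k-1},\\
 Y_k^{(k)}=\alpha_kR_{k-1},\qquad Y_j^{(k)}=Y_j^{(k-1)}(I-\alpha_kX_kR_{k-1})\quad(j<k).
\end{gathered}
\end{equation}
Induction gives $\sum_{j\le k}(I+X_j)Y_j^{(k)}=I-R_k$. For an active gate $s$ of level $j$, let $y_s^{(k)}=(Y_j^{(k)})^*w_s$. Write $y_s=y_s^{(m)}$ and $R=R_m$. Then
\begin{equation}\label{eq:base}
 \beta\sum_{s\in\text{base}}w_sy_s^*=I-R .
\end{equation}
The rows $\beta y_s^*$ do not yet form a correction, because $y_s$ depends on $\theta_s$.

\begin{lemma}\label{lem:newton}
With overwhelming probability, $\|R_k\|\le\Lambda$, $\|Y_j^{(k)}\|\le\Lambda$ and $\|R_k\|_2^2\le\delta_k$ for all $j\le k\le m$.
\end{lemma}
\begin{proof}
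At each level, a common bound for the operator norms is at most squared and multiplied by $\ell^C$. So all these norms are at most $\ell^{C2^m}\le\Lambda$.

Condition on the frames before level $k$, and suppose that $\|R_{k-1}\|_2^2\le\delta_{k-1}$. Since $X_k$ is centered, \eqref{eq:iso2} and~\eqref{eq:good} give
\[
 \E\|R_k\|_2^2\le(1-\alpha_k)^2\delta_{k-1}+\Bigl(1-\frac1\ell\Bigr)\frac{\alpha_k^2}q\Bigl(\delta_{k-1}^2+\frac{C\Lambda^4}n\Bigr)\le\delta_k-\Lambda^{-3}.
\]
Here we used $\alpha_k\ge q/2$ and $\delta_{k-1}\ge\Lambda^{-1}$. By Lemma~\ref{lem:isotropy}, with overwhelming probability $\|R_k\|_2$ exceeds its mean by at most $\Lambda^3n^{-1/2}$. This is less than $\frac12\Lambda^{-3}$, so $\|R_k\|_2^2\le\delta_k$.
\end{proof}

\section{The influence of one angle}\label{sec:influence}
Fix an active gate $s$ of level $j$. Replace $\theta_s$ by an independent copy, keeping all other active angles and all idle products. Primes denote the resulting quantities. Let $W$ be as in~\eqref{eq:W}.

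\begin{lemma}\label{lem:influence}
With overwhelming probability, $|Wy_s'-y_s|\le n^{-1/3}$.
\end{lemma}
\begin{proof}
Condition on the new angle as well. The primed system has the same law as the original, so we may assume~\eqref{eq:good} and the operator-norm bounds of Lemma~\ref{lem:newton} for both. Put $D_k=Wy_s'^{(k)}-y_s^{(k)}$ for $k\ge j$.

Neither $R_{j-1}$ nor $w_s$ involves $\theta_s$, so $D_j=\alpha_j(W-I)R_{j-1}^*w_s$. The only frame on which $W$ and $w_s$ depend lies in level $j$. For $k<j$,
\[
 (W-I)R_k^*w_s=(1-\alpha_k)(W-I)R_{k-1}^*w_s-\alpha_k\bigl[(W-I)R_{k-1}^*\bigr]X_k\bigl[R_{k-1}^*w_s\bigr].
\]
Both brackets are independent of the frames of level $k$, and the first has rank at most $2n$. Apply~\eqref{eq:spread}, starting from $(W-I)R_0^*w_s=0$. This gives $|D_j|\le\Lambda^Cn^{-1/2}$.

Now put $\widetilde X_k=WX_k'W^*$ and $\widetilde R_k=WR_k'W^*$. By~\eqref{eq:W}, $\widetilde X_k=X_k$ for $k>j$, and $\rank(\widetilde X_k-X_k)\le4n$ for every $k$. The first line of~\eqref{eq:newton} then gives
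\[
 \rank(\widetilde R_k-R_k)\le2\rank(\widetilde R_{k-1}-R_{k-1})+4n,
\]
so this rank is at most $4n2^m\le\ell n$. For $k>j$, the second line gives
\[
 D_k=(I-\alpha_k\widetilde R_{k-1}^*X_k)D_{k-1}-\alpha_k(\widetilde R_{k-1}-R_{k-1})^*X_k\,y_s^{(k-1)} .
\]
The factors on either side of $X_k$ in the last term involve only earlier frames. So~\eqref{eq:spread} applies again, and $|D_k|\le\Lambda^2|D_{k-1}|+\Lambda^Cn^{-1/2}$. Hence $|D_m|\le m\Lambda^{2m+C}n^{-1/2}\le n^{-1/3}$.
\end{proof}

\section{An exactly law-preserving correction}\label{sec:exact}
We now use the $\lceil\ell\rceil$ active segments after the base, one at a time. Let $\E_s$ denote the average over $\theta_s$ alone. Start with $U=0$ and $Z_0=I$. At stage $i$, abbreviate $Z=Z_{i-1}$, and put
\[
 X=\frac Nb\sum_{t\in\text{segment }i}w_tw_t^*-I,\qquad \zeta_s=y_s^*XZ\quad(s\in\text{base}).
\]
Give each gate $t$ of the new segment the row $(N/b)w_t^*Z$. Add $-\beta\,\E_s\zeta_s$ to each base row $s$. As $Z$ involves only variables before the new segment, no row depends on its own angle. We therefore have a correction at every stage. By~\eqref{eq:base}, its residual is
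\begin{equation}\label{eq:stage}
 Z_i=-RXZ-\beta\sum_{s\in\text{base}}w_s(\zeta_s-\E_s\zeta_s).
\end{equation}

Always $\|X_k\|,\|X\|\le N$. Hence $\hs{Z_i}\le n^{C2^mi}$, and all the variables integrated below are bounded by $e^{\ell^3}$. Complements of overwhelming events thus contribute at most $e^{-\ell^4}$ in total. We denote such terms by $\varepsilon_n$.

\subsection{Paths bound the total influence}
Fix the words and the idle products. Say that a function has \emph{order} at most $d$ if it is a sum of functions that each involve at most $d$ active angles. Orders add under multiplication and do not increase under $\E_s$. The orthogonal Hoeffding decomposition shows that a vector-valued function $f$ of order at most $d$ satisfies
\begin{equation}\label{eq:order}
 \sum_s\E|f-f^{(s)}|^2\le2d\,\E|f|^2 ,
\end{equation}
where $f^{(s)}$ is $f$ with $\theta_s$ resampled.

Expand an entry of the product of one active segment as a sum over paths of indices. A gate gives a nonconstant factor only when the path is at an end of its edge, and the path moves only at such gates. Consecutive gates of this kind intersect, so their number is at most the depth. Thus, when the depth bounds in (H3) hold, every entry of every $F_t$ has order at most $40\cT/n$. The entries of $R$ and $y_s$ are polynomials of degree at most $C2^m$ in such entries. Each stage~\eqref{eq:stage} raises this degree by at most $C2^m$. Consequently every $\rho(F_t)Z_i$ has order at most
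\begin{equation}\label{eq:d}
 d=\ell^2\cT/n .
\end{equation}

\subsection{Contraction at each stage}
Apply~\eqref{eq:iso1} with $M=1$. When the new segment satisfies (H3), averaging over its frame gives
\begin{equation}\label{eq:fresh}
 \E\hs{AXA'}^2\le\frac{\ell^C}N\hs A^2\hs{A'}^2 .
\end{equation}
With Lemma~\ref{lem:newton}, this bounds the first term of~\eqref{eq:stage}:
\begin{equation}\label{eq:first}
 \E\hs{RXZ}^2\le\ell^C\delta_m\,\E\hs Z^2+\varepsilon_n .
\end{equation}
On the event~\eqref{eq:good}, $\|\beta\sum_{s\in\text{base}}w_sw_s^*\|\le\ell^C$. So the second term of~\eqref{eq:stage} has expected squared norm at most
\begin{equation}\label{eq:second}
 \ell^C\beta\sum_{s\in\text{base}}\E|\zeta_s-\zeta_s'|^2+\varepsilon_n ,
\end{equation}
where the prime indicates that $\theta_s$ is resampled.

To estimate~\eqref{eq:second}, let $O=\rho(F_t)$, where $t$ is the last gate of the base. Put
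\[
 \hat y_s=Oy_s,\qquad \hat Z=OZ,\qquad \hat X=OXO^*,\qquad\text{so that}\quad\zeta_s=\hat y_s^*\hat X\hat Z .
\]
The operator $\hat X$ does not involve the base angles. Its frame contains the newest idle product, so that frame is Haar and independent of $\hat y_s,\hat y_s',\hat Z,\hat Z'$. Also $O'=OW$, whence $|\hat y_s-\hat y_s'|=|y_s-Wy_s'|$. Write
\[
 \zeta_s-\zeta_s'=(\hat y_s-\hat y_s')^*\hat X\hat Z+\hat y_s'^*\hat X(\hat Z-\hat Z').
\]
By~\eqref{eq:fresh} for $\hat X$, and by Lemmas~\ref{lem:newton} and~\ref{lem:influence},
\[
 \E|\zeta_s-\zeta_s'|^2\le\frac{\ell^C}N\Bigl(n^{-2/3}\,\E\hs Z^2+\Lambda^2\,\E\hs{\hat Z-\hat Z'}^2\Bigr)+\varepsilon_n .
\]
The base has $mN/\beta$ active gates, and $\beta\le N/(q\cT)$. Sum over $s$, using~\eqref{eq:order} and~\eqref{eq:d} for the second term. Together with~\eqref{eq:first} and~\eqref{eq:delta}, this gives
\[
 \E\hs{Z_i}^2\le\ell^C\Bigl(\delta_m+n^{-2/3}+\frac{\Lambda^2}n\Bigr)\E\hs{Z_{i-1}}^2+\varepsilon_n
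 \le\frac1\ell\,\E\hs{Z_{i-1}}^2+\varepsilon_n .
\]
After $\lceil\ell\rceil$ stages, $\E\hs Z^2\le N\ell^{-\ell}+2\varepsilon_n\le n^{-100}$. At each stage, the addition to any one row has expected squared norm at most $\ell^C\Lambda^2N$. There are at most $2n^5$ rows, so $\E\hs U^2\le n^8$.

\subsection{Restoring the idle segments}
Use the same formulas with the actual idle products, and give the idle gates zero rows. This defines a correction for the actual word. With the other variables fixed, $\hs U^2$ and $\hs Z^2$ are polynomials of degree at most $\ell^2$ in each idle product, and are bounded by $e^{\ell^3}$. Replace the Haar rotations by the actual products one at a time. By (H1) and Lemma~\ref{lem:transfer}, each replacement changes the expectations by at most $e^{C\ell^3-\ell^4}$. There are at most $\ell^{C}$ replacements. This proves Proposition~\ref{prop:main}.\qed

\section{Total variation and the proofs of the theorems}\label{sec:tv}
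The next lemma needs no additional steps of the walk. This is why the leading constant survives.

\begin{lemma}\label{lem:tv}
Suppose that a random word of length $T\le n^6$ has a correction satisfying~\eqref{eq:goal}. The total-variation distance between $\pi$ and the law of $F$ given the word has expectation at most $Cn^{-2}$.
\end{lemma}
\begin{proof}
Fix the word. Expectations are over the angles until the last step.

\emph{Lipschitz tests.} For $h\in\g$, the field $Uh$ on the torus of angles has divergence zero, and $JUh=h-Zh$. For smooth $f$ and $x\in\SO(n)$, integration by parts gives
\[
 \frac d{dt}\Big|_{t=0}\E f(Fe^{th}x)=\E\,\frac d{dt}\Big|_{t=0}f(Fe^{tZh}x).
\]
Thus $x\mapsto\E f(Fx)$ has Lipschitz constant at most $\Lip(f)\,\E\|Z\|$. Its Haar average is $\int f\,d\pi$. By approximation, every Lipschitz $f$ satisfies
\begin{equation}\label{eq:lip}
 \Bigl|\E f(F)-\int f\,d\pi\Bigr|\le C\sqrt n\,\Lip(f)\,\E\|Z\| .
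\end{equation}

\emph{Small translations.} Let $a=n^{-12}$. Choose a smooth $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi=\chi_0(a\Tr B^{-1})$, extended by zero where $B$ is singular. The field $\xi=\chi J^*B^{-1}h$ is smooth, and $J\xi=\chi h$.

We have $\partial_sw_s=0$ and $|\partial_sw_t|\le1$, so $\|\partial_sB\|\le2T$. On the support of $\chi$, $\Tr B^{-1}\le2/a$. Hence $|\partial_s\chi|\le CT/a$ and $|\operatorname{div}\xi|\le CT^2a^{-2}|h|$. Integration by parts now gives
\[
 \frac d{dt}\E[\chi f(Fe^{th})]=-\E[f(Fe^{th})\operatorname{div}\xi].
\]
Smooth tests determine the variation norm. Thus, for every Borel set $A$,
\begin{equation}\label{eq:shift}
 |\PP(Fe^h\in A)-\PP(F\in A)|\le\PP(\chi<1)+CT^2a^{-2}|h| .
\end{equation}
If $\|Z\|\le1/2$, then $U(I-Z)^{-1}$ is a right inverse of $J$. The least squared Hilbert--Schmidt norm of a right inverse is $\Tr B^{-1}$, so $\Tr B^{-1}\le4\hs U^2$. Consequently
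\[
 \PP(\chi<1)\le4\,\E\hs Z^2+4a\,\E\hs U^2 .
\]

\emph{Combining the two.} Let $\eta=n^{-38}$, and let $f(x)$ be the proportion of the ball of radius $\eta$ about $x$ that lies in $A$. Then $\int f\,d\pi=\pi(A)$. The group has nonnegative curvature, so Bishop--Gromov volume comparison gives $\Lip(f)\le N/\eta$. Average~\eqref{eq:shift} over the ball and apply~\eqref{eq:lip} to $f$. We obtain
\[
 |\PP(F\in A)-\pi(A)|\le4\,\E\hs Z^2+4a\,\E\hs U^2+CT^2a^{-2}\eta+Cn^{5/2}\eta^{-1}\E\|Z\| .
\]
Take the supremum over $A$ and average over the word. By~\eqref{eq:goal}, each term is $O(n^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cT$ be the maximum in the theorem, so that $N\le\cT\le n^5$, and take $b=\lfloor\cT\ell^{-25}\rfloor$. By Lemma~\ref{lem:tv}, it suffices to check the hypotheses of Proposition~\ref{prop:main}.

One step of the walk is the positive operator $\sum p_e\Pi_e$. By Lemma~\ref{lem:gap}, (H1) holds for an idle word of length $C\ell^4/\lambda\le C'b/\ell$.

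Let $r_{\min}=\min_{e\in E}r_e\ge n/2$, so that $p\le v/r_{\min}$. Lemma~\ref{lem:potential} and the spectral theorem give
\[
 \sum_{k<b}\ip v{\Q^kv}\le2b+4\cE(\psi),\qquad
 \sum_{k<b}\Q^kv=\frac{2b}n+2\psi-2\Q^b\psi\le\frac{2b+8H}n .
\]
By~\eqref{eq:overlap} and the first bound,
\[
 \E\hs B^2\le b\Bigl(1+2\sum_{k<b}\ip p{\Q^kp}\Bigr)
 \le\frac b{r_{\min}^2}\Bigl(\sum_ep_er_e^2+8\cE(\psi)+4b\Bigr)
 \le\frac bN\bigl(\kappa(2K-N)+8b\bigr).
\]
This is at most $(1+1/\ell)\Gamma b$. By the second bound, the expected number of meetings from any pair is at most $(2b+8H)/N\le10\Gamma\ell^2$. Lemma~\ref{lem:norm} gives the bound on $\|B\|$ in (H3).

Since $G$ is regular, $\E(-a_e^2)=\frac2nI$. So $\Ric B$ is a sum of $b$ martingale differences, each of squared norm at most $2$. This gives $\E\hs{\Ric B}^2\le2b$. Azuma's inequality in Hilbert space~\cite[Theorem~3.5]{Pinelis} gives $\PP\{\hs{\Ric B}^2>b\ell^8\}\le2e^{-\ell^8/4}$.

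Finally, the depth is at least $k$ with probability at most $\binom bk(4/n)^{k-1}$. For $k=\lceil20b/n\rceil\ge n\ell^{-26}$, this is at most $n(e/5)^k$. All three hypotheses hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Here each angle is used once. Let $Z_0=I$ and $Z_s=(I-w_sw_s^*)Z_{s-1}$, and let the $s$th row of $U$ be $w_s^*Z_{s-1}$. This is a correction with residual $Z_T$, and $\hs U^2=N-\hs{Z_T}^2\le N$. Applying~\eqref{eq:token} to $\rho(F_s)Z_sZ_s^*\rho(F_s)^*$ gives
\[
 \E\hs{Z_T}^2=\ip{\mathbf1}{(\Q-p)^T\mathbf1},
\]
where $p$ acts by multiplication. The operator $\Q-p$ is an average of projections, so it is positive semidefinite.

Let $f$ be a function on pairs, with mean $\bar f$. By~\eqref{eq:CLR}, $|f|^2\le2\lambda^{-1}\cE(f)+N\bar f^2$. By Lemma~\ref{lem:potential}, $(n-1)\bar f=\ip vf-2\ip\psi{(I-\Q)f}$. Cauchy--Schwarz and~\eqref{eq:potential} give
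\[
 N\bar f^2\le(2K-N)\Bigl(\cE(f)+\sum_ep_ef(e)^2\Bigr).
\]
Since $\lambda^{-1}\le K$, we conclude that $I-(\Q-p)\succeq I/(4K)$. Thus $\E\hs{Z_T}^2\le Ne^{-T/(4K)}$. Apply Lemma~\ref{lem:tv} with $T=\lceil368K\ell\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sweep}]
Take $\cT=(1+2g)N$. The hypothesis implies $|E|\le2N\ell^{-30}$. We may therefore let both kinds of segment consist of whole sweeps, and we have $b\le N/\ell$.

The projections onto the planes of a perfect matching sum to $I$, so $\Ric B=0$. The depth is at most the number $2b/n$ of matchings. By~\eqref{eq:overlap}, $\E\hs B^2\le(1+2g)b$. Lemma~\ref{lem:norm} applies with $A=1+g$. This proves (H2) and (H3).

For (H1) we use the detectability lemma~\cite{AAV}. It concerns projections $\Pi_e$, each commuting with all but $D$ others, such that $\sum(I-\Pi_e)\succeq\sigma I$. It states that their product, in any order, has squared norm at most $(1+\sigma/D^2)^{-1}$. Apply it in each nontrivial irreducible representation, with $D=2\Delta$ and, by Lemma~\ref{lem:gap}, $\sigma=c\lambda|E|$. One sweep then contracts by $\exp(-c\lambda|E|/\Delta^2)$. So an idle length $C\ell^4\Delta^2/\lambda\le C'b/\ell$ suffices. Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:tv}.
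\end{proof}

\section{Lower bounds, examples, and cutoff}\label{sec:cutoff}
We now prove Corollary~\ref{cor}. For a regular graph, let $1=\mu_1>\mu_2\ge\dots\ge\mu_n$ be the eigenvalues of simple random walk. Then
\[
 \lambda=\frac2n(1-\mu_2),\qquad \frac KN=\frac{n}{(n-1)^2}\sum_{j\ge2}\frac1{1-\mu_j}.
\]
If the graph is vertex-transitive, $\psi$ has constant diagonal, and hence $H\le2K$.

\subsection{Expanders}
Use $(1-\mu)^{-1}=1+\mu+\mu^2/(1-\mu)$, together with $\sum_j\mu_j=0$ and $\sum_j\mu_j^2=n/\Delta$. This gives $K/N\le1+(\Delta\gamma)^{-1}+o(1)$. Moreover $\lambda^{-1}\le n/(2\gamma)$ and $H\le2n/\lambda\le n^2/\gamma$. Theorem~\ref{thm:main} gives the upper bound in (a).

For the lower bound, call a gate redundant if the last earlier gate intersecting it lies on the same edge. It then merges with that gate. Among $t$ gates, the expected number of redundant ones is at least $(t-n)/(2\Delta-1)$. Changing one edge changes this number by at most five, so it has standard deviation $O(\sqrt t)$. Fix $\eta>0$. At time $t=\lfloor(1-\eta)\frac{2\Delta-1}{2\Delta-2}N\rfloor$, with probability tending to one, fewer than $N$ angles remain after merging. On that event the endpoint lies in a fixed Haar-null set. This proves (a).

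\subsection{The hypercube and butterflies}
Let $n=2^d$. The graph is edge-transitive, $\lambda^{-1}=nd/4$, and
\[
 \frac KN\sim2^{-d}\sum_{k\ge1}\binom dk\frac d{2k}\longrightarrow1 .
\]
So Theorem~\ref{thm:main} gives $\tm\sim N$.

In the sweep, tokens that have just met differ in the coordinate just updated. They cannot meet during the next $d-1$ matchings. To meet in any later matching, they must agree in the $d-1$ coordinates updated immediately before it. At each update, agreement has conditional probability at most $1/2$. The probability of a meeting is thus at most $2/n$ per matching, and $g=O(1/\ell)$. Theorem~\ref{thm:sweep} gives $\tm\sim N$, which amounts to $(1+o(1))n/d$ sweeps. This proves (b).

\subsection{Tori}
Tori are edge-transitive and have $\lambda^{-1}\asymp n^{1+2/d}$. The usual eigenvalue sums give $K/N\to\mathsf G_d$ for $d\ge3$, $K\asymp n^2\log n$ for $d=2$, and $K\asymp n^3$ for $d=1$. Theorems~\ref{thm:main} and~\ref{thm:all} give the upper bounds in (c).

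For the remaining lower bounds we use Wilson's method~\cite{Wilson}. Let $\phi$ be the unit cosine eigenvector of $L$ with eigenvalue $\lambda$, so that $\|\phi\|_\infty^2\le2/n$. Put $D=\diag\phi$ and $\Phi(F)=\Tr(DFDF^T)$. Then $\Phi(I)=1$, and $\Phi$ is an eigenfunction of the walk with eigenvalue $1-\lambda/2$. A rotation on $\{x,y\}$ changes $\Phi$ by at most $2|\phi_x-\phi_y|\,\|\phi\|_\infty$. One step therefore has conditional variance at most $8\lambda/n$. It follows that $\Phi$ has variance at most $16/n$, both at every time and under $\pi$. Chebyshev's inequality gives $\tm\ge c\lambda^{-1}\log n$. This proves (c).

\subsection{Hitting times larger than the dimension}
Take a $4$-regular expander on $n/k$ vertices. Replace each vertex by a block, namely a $k$-clique with two disjoint edges removed. Attach the four expander edges at the four vertices that lost an edge. The resulting graph is $(k-1)$-regular.

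Let $\cE_1(f)$ be the Dirichlet energy of $f$ with unit conductances. Each block has Laplacian gap at least $k-2$. So the sum of the squared deviations of $f$ from its block means is at most $\cE_1(f)/(k-2)$, and the block means have energy at most $C\cE_1(f)$ on the expander. Hence $|f(x)-f(y)|^2\le C\cE_1(f)$ and $|f-\bar f|^2\le Ck\cE_1(f)$. As $|E|\asymp nk$, we obtain $H\le Ckn^2$ and $\lambda^{-1}\le Cnk^2$. Theorem~\ref{thm:main} gives $\tm\le Ckn^2$.

Conversely, move all gates within blocks to one end of the product. Each gate between blocks becomes a rotation in a plane spanned by two unit vectors, one from each of two blocks. It thus carries at most $2k-1$ parameters. The gates within blocks carry at most $nk/2=o(N)$ parameters in total. A fraction $4/(k(k-1))$ of the edges join blocks. So at time $ckN$ the endpoint lies in a fixed Haar-null set, with probability tending to one. Hence $\tm\ge ckN$. Since $H/\ell^2$ and $\lambda^{-1}\ell^{30}$ must also be compared with this, we check $K$ directly: vertices in different blocks have resistance at least $|E|/4$, because four edges leave each block, and so $K\ge ckn^2$. This proves (d).

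\section{Scope of the results}\label{sec:scope}
The term $o(1)$ in Theorems~\ref{thm:main} and~\ref{thm:sweep} is $O((\log\log n)^{-1/2})$. The exponent $30$ has not been optimized, and no useful bound for moderate $n$ is claimed. Idle segments are ordinary steps of the walk and are included in every count.

Three questions remain open. For bounded degree we determine the order of the mixing time on expanders and on tori of dimension at least three, but we do not prove cutoff. On the two-dimensional torus, our bounds differ by a factor $\log n$. Finally, Corollary~\ref{cor} shows that the hitting time is the correct order on a range of scales, but we do not assert a matching lower bound for every graph.

\subsection*{External inputs}
Beyond standard facts about electrical networks, martingales and volume comparison, the proofs use the gaps~\eqref{eq:CCL} and~\eqref{eq:CLR}, Lieb's concavity theorem, concentration on $\SO(n)$, the decomposition of curvature tensors, and, for sweeps, the detectability lemma. No theorem from a preprint is assumed.

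\end{document}
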